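\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\sHom}{\underline{\Hom}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem*{conv*}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
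\newtheorem{example}[equation]{Example}

\begin{document}

\title{On the classification of stabilizer codes in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify three-dimensional translation invariant topological Pauli stabilizer codes on qudits of prime dimension, fracton codes included, up to coarse-graining and locality preserving Clifford unitaries. Apart from its toric code summands, a code is determined by a finite multipartite stabilizer state, whose parties are branches of a curve, and by a class in a Grothendieck group of hermitian vector bundles on that curve. As an application we determine all foliated fracton phases of such codes.
\end{abstract}

\tableofcontents

\section{Introduction}

In 2013 Jeongwan Haah \cite{Haah13} showed that a translation invariant Pauli stabilizer code is an object of commutative algebra, namely an isotropic submodule of a symplectic module over a ring of Laurent polynomials. In the plane the classification problem has a complete solution. If the qudits have prime dimension $p$, every topological code becomes a sum of toric codes once the unit cell is enlarged \cite{Bombin,Haah21}.

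In three dimensions there are codes, such as the cubic code \cite{Haah11} and the X-cube model \cite{VHF}, whose point charges cannot move freely. These \emph{fracton} codes have an infinite module of charges, supported on a curve in the torus $\Spec \F_p[\Z^3]$. Enlarging the unit cell splits off further nontrivial codes \cite{Haah14}. Dua, Sarkar, Williamson and Cheng \cite{DSWC} computed this splitting in many examples, and described the classification problem in three dimensions as ``completely open''.

One approach is to disregard what splits off. Shirley, Slagle, Wang and Chen \cite{SSWC} identify codes which differ by stacks of two-dimensional layers, and call the resulting classes \emph{foliated phases}. The group of charges modulo planons (the charges mobile in a plane) is an invariant of foliated phases \cite{SSC}. Finer invariants appear in \cite{WQDH}, and an extension to fractal models in \cite{DSWC}.

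Another approach is to describe a code by its excitations and their statistics. Ruba and Yang \cite{RY} introduced charge modules and their braiding in all dimensions. Recently Shirley, Wickenden, Yang, Beaudry and Hermele \cite{SWYBH} have developed a general algebraic theory of abelian fractons, and CSS codes have been characterized by their fusion theories in \cite{CSS}. For a fracton code these descriptions are again infinite. It remains to decide when two of them become isomorphic after the unit cell is enlarged, and to list the possibilities. Explicit answers are known when there are finitely many charges (see \cite{LiW} for CSS codes), and when all charges are planons moving in parallel planes \cite{WSBH}. The purpose of this article is to treat arbitrary charges.

\begin{center}$***$\end{center}

We attach three invariants to a code. The first is the number $t$ of its toric code summands, together with a bit $f$ which, for $p=2$, records whether there is a mobile fermion. The second is a vector bundle $N$, with a hermitian form, on the normalization of the supporting curve. The third, which we call the \emph{state}, is finite. It consists of a symplectic space $W$, decomposed into parties indexed by branches of the curve, and a Lagrangian subspace $V\subseteq W$. For qubits there are in addition a quadratic form and some signs.

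The role of layers is played by the \emph{smooth} codes, whose charges form a vector bundle on the normalization. We prove the following.
\begin{enumerate}
\item For every $p$, two codes differ by smooth codes if and only if they have the same $t$ and $f$ and isomorphic states (Theorem~\ref{thm:smooth}).
\item For every $p$, they are in the same phase if and only if, moreover, an obstruction vanishes in the Grothendieck group of smooth codes. For odd $p$ this just means that the bundles $N$ have the same rank and determinant (Theorem~\ref{thm:main}).
\end{enumerate}
The description by rank and determinant also holds for $p=2$, unless the support has a component which is stable under inversion and is not a subtorus. In that case we do not compute the Grothendieck group.

For foliated phases the answer is entirely explicit. Fix $m$ directions of planes and set the toric code summands aside. Corollary~\ref{cor:foliated} then gives a bijection
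\[
\left\{\begin{array}{c}\text{foliated phases with}\\ \text{the given $m$ directions}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{$m$-partite stabilizer states without}\\ \text{unentangled qudits, up to local Cliffords}\end{array}\right\}.
\]
For qubits one has to take real states and real Clifford operations. The X-cube model corresponds to the GHZ state. For odd $p$ it follows that, with three directions, the X-cube model and its two-directional analogue generate everything.

The proof runs as follows. We first split off the toric codes and replace what remains by a quadratic form on its charges (Propositions~\ref{prop:mobile} and~\ref{prop:theta}). This step follows the ideas of \cite{Haah21,RY,SWYBH,CSS}, and we include it in order to have the precise form we need. Next we use that coarse-graining by the factor $p$ is the Frobenius map, an observation exploited in \cite{Haah14}. It turns modules of finite length into sums of residue fields, and it makes modules on a curve almost smooth, as in \cite{Shibuta}. The finite remainder is the state. Codes with the same state are compared by gluing along discriminant forms, a method due to Wall \cite{Wall} (Lemma~\ref{lem:glue}). Finally, Frobenius creates enough hyperbolic summands for a cancellation argument in the manner of Bass \cite{Bass} (Proposition~\ref{prop:cancel}).

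\begin{conv*}
We fix a prime $p$ and write $k=\F_p$. All equivalences are Clifford, and codes are compared on a fixed lattice, without rescaling. We make no claim about non-Clifford circuits.
\end{conv*}

\section{Definitions and basic results}\label{sec:basic}

Let $\Lambda\cong\Z^3$, written multiplicatively. Let $\Lambda_n$ be the subgroup of $n$th powers, and let $R_n=k[\Lambda_n]$, with the involution $\bar g=g^{-1}$. A structure over $R_n$ has \emph{level} $n$. \emph{Coarse-graining} is restriction to a level divisible by $n$, and \emph{eventually} means at all sufficiently divisible levels. We often omit the index $n$. In this section modules are finitely generated. Recall that projective $R$-modules are free \cite{Swan}.

A \emph{form} is a $k$-valued bilinear form invariant under $\Lambda_n$. A form $\xi$ on a free module $P$ is \emph{local} if each sum $\sum_g\xi(a,ga')g$ is finite. Local forms thus correspond to $R$-valued sesquilinear forms, or to maps $P\to P^*$, where $P^*$ is $\Hom_R(P,R)$ with the conjugate action. The alternating local forms are exactly those of the shape $\xi-\xi^T$.

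\begin{defi}
A \emph{code} is a triple $\sC=(P,\lambda,L)$, where $P$ is free, $\lambda$ is an alternating local form inducing $P\cong P^*$, and $L=L^\perp$ is a submodule. It is \emph{trivial} if $L$ is a direct summand. Two codes are \emph{in the same phase}, written $\sC\sim\sC'$, if they eventually become isometric after adding trivial codes.
\end{defi}

Here $P$ is the module of Pauli operators, $\lambda$ records their commutators, and $L$ is the stabilizer group. The equality $L=L^\perp$ expresses topological order, and isometries are Clifford quantum cellular automata; see \cite{Haah13,RY}.

We need one fact about Witt groups. By the Laurent extension theorem of Novikov and Ranicki (\cite{Ranicki}, reproved in \cite{Haah22}), the Witt group of nonsingular $\pm$-quadratic forms over $k[\Z^d]$ is a sum of $L$-groups of $k$, one for each subset of a basis. The summand belonging to a subset consists of forms extended from the sublattice it spans. It vanishes if the subset has odd size, and it is always killed by $4$. Consequently:
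\begin{itemize}
\item[(W)] For $d$ odd, every nonsingular $\pm$-quadratic form over $k[\Z^d]$ becomes stably hyperbolic over the sublattice of fourth powers.
\end{itemize}
In particular, after coarse-graining and adding a trivial code, $(P,\lambda)$ is the usual Pauli module of a lattice of qudits.

A \emph{pair} $X=(P,L)$ consists of a free module and a submodule with $P/L$ torsion-free. Morphisms are linear maps respecting the submodules, and the dual pair is $X^*=(P^*,L^\perp)$. The \emph{stable category} is the quotient by the maps which factor through a pair whose submodule is a direct summand; we call such pairs trivial. The functor $X\mapsto P/L$ identifies it with the category of torsion-free modules modulo projectives. Its morphism groups are written $\sHom$.

Let $\Alt(X)$ be the group of alternating local forms on $P$ which vanish on $L\times L$, modulo the forms $\xi-\xi^T$ with $\xi\colon X\to X^*$ stably zero. Since $\Alt$ vanishes on trivial pairs, it is a functor on the stable category. A class in $\Alt(X)$ is \emph{nondegenerate} if the induced map $X\to X^*$ is a stable isomorphism.

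\begin{lemma}\label{lem:stable}
At each level, codes up to isometry and addition of trivial codes correspond bijectively to stable isomorphism classes of pairs $X$ equipped with a nondegenerate class in $\Alt(X)$.
\end{lemma}

\begin{proof}
Let $\varphi\colon X\to X'$ be a stable isomorphism of codes with $\lambda-\varphi^*\lambda'=\xi-\xi^T$, where $\xi$ factors through a trivial pair $T$. The factorization gives a map from $X$ to the trivial code $T\oplus T^*$ which pulls its form back to $\xi-\xi^T$. We obtain an isometric embedding $X\to X'\perp(T\oplus T^*)$. Its adjoint is a retraction of pairs, so it has an orthogonal complement. The complement is a stably zero code, and hence a trivial one.

Now let $\lambda$ be a nondegenerate class on a pair $(P,L)$. Give $P_1=P\oplus P^*$ the sum of $\lambda$ and the hyperbolic form. This form is unimodular, and $(P_1,L)$ represents the same object. The surjection $P_1/L\to P_1/L^\perp$ is a stable isomorphism, so it splits and its kernel $J=L^\perp/L$ is free. Lift $J$ to $L^\perp$. Every functional on $J$ extends to $P_1/L$ and is therefore represented by an element of $L^\perp$. Thus the form is unimodular on $J$, and $(J^\perp,L)$ is the required code.
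\end{proof}

Let $Q$ be a module of dimension at most one, with a presentation $\partial\colon F_1\to F_0$. Put $X_Q=(F_1,\ker\partial)$; this pair corresponds to the syzygy $\Omega Q$. Since $\Hom(Q,R)=\Ext^1(Q,R)=0$, we have $\sHom(X_Q,X_{Q'})=\Hom(Q,Q')$, and maps $\Omega Q\to R$ extend uniquely to $F_0$.

We call $Q$ \emph{pure} if it has no nonzero submodule of finite length. It then has projective dimension at most two, and $X_Q^*=X_{Q^\vee}$, where $Q^\vee$ is the conjugate of the pure module $\Ext^2(Q,R)$. We also put $Y=X_k$. By self-duality of the Koszul complex, $Y^*$ corresponds to $\Omega^2k$. It is represented by $(R^3,Rl)$, where the entries of $l$ generate the augmentation ideal.

\begin{lemma}\label{lem:die}
Every module of finite length is eventually a sum of copies of $k$. Every class in $\Ext^1(M,k)$, for any module $M$, eventually vanishes. So does every class in $\Ext^2(k,Q)$ if $\dim Q\le1$.
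\end{lemma}

\begin{proof}
The first statement is clear. The colimit of the groups $\Ext^1_{R_n}(M,k)$ is $\Ext^1_R(M,I)$, where $I$ is the module of periodic functions $\Lambda\to k$. This is the union of the finite length submodules of the injective module $\Hom_k(R,k)$, so it is injective. The colimit of the groups $\Ext^2_{R_n}(k,Q)=\Ext^2_R(k[\Lambda/\Lambda_n],Q)$ is $\bigoplus_{\mathfrak m}H^2_{\mathfrak m}(Q)=0$.
\end{proof}

\begin{lemma}\label{lem:kernel}
The kernel of $\Alt(X_Q)\to\sHom(X_Q,X_Q^*)$ is zero for odd $p$. For $p=2$ it is $\Hom_R(Q,k)$. A functional $\ell$ corresponds to $\partial^*\nu$, where $\nu$ is any symmetric local form on $F_0$ with $\nu(a,a)=\ell(a)$.
\end{lemma}

\begin{proof}
The stably zero maps $X_Q\to X_Q^*$ are the forms $\rho_1(\partial a,a')+\rho_2(\partial a',a)$, with $\rho_1,\rho_2$ local pairings on $F_0\times F_1$. Suppose $\lambda$ is of this shape, and subtract $\rho_1(\partial a,a')-\rho_1(\partial a',a)$. The result kills $\ker\partial$ in one variable, and by skew-symmetry in both. It is therefore $\partial^*\nu$ for a unique skew-symmetric local form $\nu$ on $F_0$. If $\nu$ is alternating, as it is for odd $p$, the class of $\lambda$ is zero. For $p=2$ the function $\nu(a,a)$ is linear and vanishes on $\partial F_1$, so it defines $\ell$.

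Conversely, suppose $\nu(\partial a,\partial a')=\rho(\partial a,a')-\rho(\partial a',a)$. Taking $a\in\ker\partial$ gives $\rho(-,a)=0$. Hence $\rho(-,a')=\rho'(-,\partial a')$ for some $\rho'$, and $\nu=\rho'-\rho'^T$ is alternating.
\end{proof}

\begin{lemma}\label{lem:loops}
Every class in $\Alt((Y^*)^t)$ eventually vanishes.
\end{lemma}

\begin{proof}
Maps in $\sHom(Y^*,Y)=\Ext^1(k,k)$ eventually vanish. It thus suffices to take $t=1$ and to show that eventually $\lambda=\xi-\xi^T$ with $\xi$ vanishing on $L\times L$. For odd $p$ take $\xi=\lambda/2$.

Let $p=2$. For any pair and any $\xi$ with $\lambda=\xi-\xi^T$, the function $\xi(a,a)$ is linear on $L$. It defines a class in $\Ext^1(P/L,k)$ which depends only on $\lambda\in\Alt(X)$ and is natural in $X$. Pass to a level where this class vanishes, and use the model $(R^3,Rl)$ at that level. The $R$-valued form of $\xi$ then takes on $(l,l)$ a value which is fixed by the involution and has no constant term. So it is a sum of elements $g+\bar g=(g-1)(\bar g-1)$. Each $g-1$ is $u(l)$ for some $u\colon R^3\to R$. Subtracting the symmetric forms $u\bar u$ from $\xi$ makes it vanish on $L\times L$.
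\end{proof}

For $M$ of dimension at most one, the pair $X_M\oplus X_M^*$ with its hyperbolic form is a CSS code, which we denote by $\sC(M)$. The three-dimensional toric code is $\sT=\sC(k)$. For $p=2$, adding the nonzero class of $\Alt(Y)$ to its form gives the fermionic toric code $\sT_F$.

\begin{prop}\label{prop:mobile}
Every code is in the same phase as a sum
\[
(X_Q,\lambda_Q)\perp\sT^{t-f}\perp\sT_F^{f},
\]
where $Q$ is pure, $f\in\{0,1\}$, $f\le t$, and $f=0$ for odd $p$. Two such sums are in the same phase if and only if they have the same $t$ and $f$ and the objects $(X_Q,\lambda_Q)$ are eventually isomorphic, where for $f=1$ we may change $\lambda_Q$ by a functional as in Lemma~\ref{lem:kernel}.
\end{prop}

\begin{proof}
Choose a surjection $G\to L$ with $G$ free, and let $Q'$ be the cokernel of $P\cong P^*\to G^*$. Then $P/L=\Omega Q'$, so $L$ has projective dimension at most one. Dualizing a resolution of $L$ gives an exact sequence
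\[
0\to Q_1\to Q'\to\Omega Q_2\to0,
\]
where, up to conjugation, $Q_1=\Ext^2(Q',R)$ has dimension at most one and $Q_2=\Ext^3(Q',R)$ has finite length. By Lemma~\ref{lem:die}, eventually the sequence splits, $Q_2=k^{t'}$, and $Q_1=Q\oplus k^t$ with $Q$ pure. Hence
\[
X\cong(Y^*)^{t'}\oplus X_Q\oplus Y^t .
\]

We have $\sHom(Y,X_Q)=\Hom(k,Q)=0$ and $\sHom(X_Q,Y^*)=\sHom(Q,\Omega k)=0$, and likewise $\sHom(Y,Y^*)=0$. Isomorphisms between such decompositions are therefore triangular, with invertible diagonal blocks. Apply this to $\lambda\colon X\to X^*$. We find that $t=t'$, that the outer summands pair perfectly, and that $\lambda$ is nondegenerate on $X_Q$. The summand $X_Q$ is orthogonal to $Y^t$. Replacing it by the graph of a map $X_Q\to Y^t$, we make it orthogonal to $(Y^*)^t$ too. The form on $(Y^*)^t$ eventually vanishes by Lemma~\ref{lem:loops}. The form on $Y^t$ is zero for odd $p$, and is a functional $\phi$ on $k^t$ for $p=2$. A change of basis gives the stated normal form.

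By triangularity, an isometry preserves $t$ and the vanishing of $\phi$. It maps $X_Q$ to the graph of some $\chi\colon X_Q\to Y^t$, on which the form is $\lambda_Q+\phi\chi$. Conversely, any such graph is a nondegenerate summand whose complement has the same $t$ and $\phi$. If $\phi\ne0$, every functional on $Q$ is of the form $\phi\chi$.
\end{proof}

\section{Charge forms}

For the rest of the article we fix a finite union of curves $Z\subset\Spec R_1$ which is stable under the involution. Its image in $\Spec R_n$ is denoted $Z_n$, with reduced coordinate ring $O_n$. A code is \emph{supported on $Z$} if its module $Q$ is eventually supported on $Z_n$. Any finite collection of codes is supported on a common $Z$.

Only finitely many places of $Z$ define a nonzero valuation on $\Lambda$. Fix a primitive element $z\in\Lambda$ on which none of these valuations vanishes. Then $O_n$ is finite over $A_n=k[z^{\pm n}]$, and a pure module $Q$ supported on $Z_n$ is a free $A_n$-module of finite rank. A form $b$ on such a module is \emph{local} if each sum $\sum_jb(a,z^{nj}a')z^{nj}$ is finite. Such forms correspond to maps from $Q$ to the conjugate of $\Hom_{A_n}(Q,A_n)$, a module which will be identified with $Q^\vee$ in the next proof.

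\begin{defi}
A \emph{charge form} is a pure module $Q$ supported on $Z_n$, with an invariant quadratic form $\theta\colon Q\to k$ whose polarization
\[
b(a,a')=\theta(a+a')-\theta(a)-\theta(a')
\]
is local and induces $Q\cong Q^\vee$. The \emph{hyperbolic} charge form $\Hyp(M)$ is $M\oplus M^\vee$, with $\theta$ given by evaluation.
\end{defi}

The formula for $\theta$ below is the T-junction process of Levin and Wen \cite{LW}, applied after projecting along $z$. See \cite{STSH} for the self-statistics of fractons.

\begin{prop}\label{prop:theta}
Let $Q$ be pure and supported on $Z_n$. There is an injective homomorphism $\lambda\mapsto\theta_\lambda$ from $\Alt(X_Q)$ to the invariant quadratic forms on $Q$ with local polarization. It is natural in $Q$, commutes with coarse-graining, and sends the class of a functional $\ell$ to $\ell$. The class $\lambda$ is nondegenerate if and only if $(Q,\theta_\lambda)$ is a charge form. Every such quadratic form is eventually in the image.
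\end{prop}

\begin{proof}
Let $C_\bullet$ be the cellular chain complex of the square tiling of the plane, on which $\Lambda$ acts through $\Lambda/\langle z\rangle\cong\Z^2$. With the diagonal action, $F_\bullet=C_\bullet\otimes_kQ$ is a free resolution of $Q$ at every level, and we use it to represent $X_Q$. We write $ca$ for $c\otimes a$. A local form pairs distant cells trivially. It can therefore be evaluated on two infinite chains, provided that only finitely many pairs of their cells are close.

Let $r_1,r_2,r_3$ be the rays from the origin in the directions east, north and west, with indices taken modulo $3$. Let $D_i$ be the sector with $\partial D_i=r_i-r_{i+1}$. Define
\[
\theta_\lambda(a)=\sum_{i}\lambda(r_ia,r_{i+1}a).
\]
Adding one finite chain to all three rays does not change this sum, because $\lambda$ is alternating. Adding the boundary of a strip $D$ along $r_i$ to that ray changes it by $\lambda(\partial Da,\partial D_{i+1}a)=0$. Any translation of the rays is a composite of such moves, so $\theta_\lambda$ is invariant. Forms $\rho(\partial c,c')-\rho(\partial c',c)$ give $\theta_\lambda=0$ by cyclic cancellation. For $p=2$ the form $\partial^*\nu$ gives $3\ell=\ell$.

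For any local form $\lambda$ on $F_1$ which vanishes on boundaries, there is a unique local pairing $\mu$ on $F_2\times F_0$ with $\lambda(\partial D,c)=\mu(D,\partial c)$. Evaluation on the fundamental cycle $\Pi=D_1+D_2+D_3$ identifies the cokernel of $F_1^*\to F_2^*$ with the conjugate of $\Hom_{A_n}(Q,A_n)$. The map $Q\to Q^\vee$ induced by $\lambda$ is then, up to sign, the form $\mu(\Pi a,[0]a')$, which we call the \emph{braiding} of $\lambda$. For alternating $\lambda$, the polarization of $\theta_\lambda$ is
\[
-\sum_i\lambda\big((r_i-r_{i+1})a,\,r_{i+2}a'\big)=\sum_i\mu(D_ia,[0]a')=\mu(\Pi a,[0]a').
\]
This proves the assertion on nondegeneracy. Together with Lemma~\ref{lem:kernel} it also proves injectivity.

Finally, let $\theta$ be given, with polarization $b$. Let $I(c,c')$ be the intersection number of $c$ with the translate of $c'$ by $(\frac12,\frac12)$. With a suitable orientation, $I\otimes b$ has braiding $b$ and its transpose has braiding $-b$. For odd $p$ its antisymmetric part is the required $\lambda$.

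Let $p=2$. Then $I+I^T$ has zero braiding. The argument of Lemma~\ref{lem:kernel}, applied to the resolution $C_\bullet$ of $k$ over $k[\Z^2]$, gives $I+I^T=\rho+\rho^T+\partial^*\nu$. Here $\nu$ is symmetric, and $\rho$ factors through $\partial$ in its first variable. Since $b$ is alternating, so is $\nu\otimes b$; write it as $\eta+\eta^T$. The form $(I+\rho)\otimes b+\partial^*\eta$ is symmetric, vanishes on boundaries, and has braiding $b$. Its diagonal is a functional on $\Omega Q$, which eventually extends to $F_0$ by Lemma~\ref{lem:die}. Adding the pullback of a symmetric form on $F_0$ with this diagonal, we get an alternating $\lambda$ with braiding $b$. Now $\theta-\theta_\lambda$ is an invariant functional, so it too lies in the image.
\end{proof}

A phase supported on $Z$ is thus the same thing as $t$, $f$ and a charge form up to eventual isometry, where $\theta$ is taken modulo periodic functionals if $f=1$. The code $\sC(M)$ has charge form $\Hyp(M)$ when $M$ is pure.

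\section{The state of a code}

Let $K_n$ be the total ring of fractions of $O_n$, and let $S_n\subset K_n$ be the normalization. It is a product of Dedekind domains, one for each curve of $Z_n$. We have $S_m\subseteq S_n$ if $n$ divides $m$. Since $R_{np}=R_n^p$, we also have
\[
S_{np}=S_n^p .
\]
For the same reason, a pure module supported on $Z_n$ is eventually an $O_n$-module. It then embeds in the $K_n$-module $E=Q\otimes_{A_n}k(z^n)$, which does not depend on the level.

A \emph{lattice} is a finitely generated torsion-free, hence projective, $S_n$-module. A form $\gamma$ is \emph{balanced} if $\gamma(ua,a')=\gamma(a,\bar ua')$ for all scalars $u$. A quadratic form on a lattice is \emph{split} if it equals $\gamma(a,a)$ for a balanced local form $\gamma$. This property is preserved by coarse-graining. For odd $p$ the restriction of $\theta$ to any lattice is split.

\begin{defi}
A charge form is \emph{smooth} if it is eventually a split lattice. A code is \emph{smooth} if $t=0$ and its charge form is smooth.
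\end{defi}

\begin{lemma}\label{lem:hyp}
Let $X$ be a charge form and $M\subseteq X$ a lattice with $\theta|_M=0$. Suppose there is a split lattice $U\subseteq X$ such that $b$ induces a surjection $U\to M^\vee$. Then $X\cong\Hyp(M)\perp M^\perp/M$. In particular, $U\perp(-U)\cong\Hyp(U)$ for every smooth $U$.
\end{lemma}

\begin{proof}
Let $M'\subseteq U$ be the image of an $S$-linear section, and let $\gamma$ split $\theta$ on $U$. Define $j\colon M'\to M$ by $b(ja,a')=\gamma(a,a')$ for $a'\in M'$. Then $\theta(a-ja)=0$, so $M+M'\cong\Hyp(M)$. Its orthogonal complement is isometric to $M^\perp/M$. For the last statement take $M$ to be the diagonal.
\end{proof}

\begin{lemma}\label{lem:N}
Every charge form $Q$ has a largest subgroup $N$ of finite index which is eventually a split lattice.
\end{lemma}

\begin{proof}
Choose $0\ne u\in A_n$ with $uS_nQ\subseteq Q$. Since $\theta((1-z^n)a)=b(a,(1-z^n)a)$, the lattice $(1-z^n)uS_nQ$ is split by the form $b((1-z^n)^{-1}a,a')$. If $N_1$ and $N_2$ are split lattices, the pullback of $\theta$ to $N_1\oplus N_2$ is split. The map onto $N_1+N_2$ has an $S$-linear section, so $N_1+N_2$ is split too.
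\end{proof}

We next extend $b$ to $E$. A \emph{rational form} $\varepsilon$ on $E$ is the constant term, in the expansion at $z=0$, of a balanced sesquilinear form with values in $k(z^n)$. Let $\varepsilon^*$ be the rational form given by the conjugate transpose, and put
\[
\res\varepsilon\,(a,a')=\varepsilon(a,a')-\varepsilon^*(a',a).
\]
This is the difference between the constant terms at $0$ and at $\infty$, and it is unaffected by coarse-graining. That difference identifies $k(z^n)/A_n$ with the space of functionals on $A_n$ which kill a nonzero ideal. Two consequences follow. First, $\varepsilon$ comes from an $A_n$-valued form on a lattice $U$ if and only if $\res\varepsilon$ vanishes on $U$. Second, as $U$ is projective, every balanced form on a finite quotient of $U$ is induced by some $\res\varepsilon$.

The polarization $b$ extends uniquely to a rational form, and $b^*=b$. Thus
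\[
\langle a,a'\rangle=\res b\,(a,a')=b(a,a')-b(a',a)
\]
is a balanced alternating form on $E$. Write $U^\sharp$ for the annihilator of $U$ under this form. If $U$ spans $E$, then $b$ identifies $U^\sharp$ with $U^\vee$. In particular $Q^\sharp=Q$.

For $p=2$ we need a criterion for splitting. A maximal ideal $\fb$ of $S_n$ is \emph{ramified} if $u\equiv\bar u\pmod\fb$ for all $u$. Such an ideal contains $z^n-z^{-n}$, so there are finitely many; let $\fr$ be their product. The trace $u\mapsto u+\bar u$ is surjective away from $\fr$. Hence there is an $\alpha\in K_n$ with $\alpha+\bar\alpha=1$ and with poles only at $\fr$. Put
\[
q(a)=b(a,a)=\langle\alpha a,a\rangle,\qquad s(a)=\theta(a)-b(\alpha a,a).
\]
Then $q$ is a quadratic form on $E$ with polarization $\langle\,,\rangle$, and it vanishes on $Q$. The polarization of $s$ is $\langle\bar\alpha a,a'\rangle$.

\begin{lemma}\label{lem:split}
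Let $p=2$, and let $\theta$ be a quadratic form with polarization $b$ on an $S_n$-lattice $U\subseteq U^\sharp$. If $\theta$ is split, then $s$ vanishes on $\fr^mU$ for large $m$. Conversely, if $s$ vanishes on $\fr^mU$, then $\theta$ is split at level $2^en$ for large $e$.
\end{lemma}

\begin{proof}
If $\gamma$ splits $\theta$ and $\alpha a\in U$, then $\theta(a)=\gamma(\alpha a,a)+\gamma(a,\alpha a)=b(\alpha a,a)$.

For the converse, enlarge $m$ so that $s$ factors through $U/\fr^mU$. For $2^e\ge m$ the ring $S_{2^en}$ acts on this quotient through a product of finite fields with trivial involution. The polarization of $s$ is balanced and alternating, so it is $\rho+\rho^T$ for a balanced form $\rho$. The linear function $s(a)-\rho(a,a)$ is also the diagonal of a balanced symmetric form, because $\Tr u=\Tr u^2$ in a finite field of characteristic two. We may therefore assume $s(a)=\rho(a,a)$.

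Write $\rho=\res\varepsilon$, and put $\gamma(a,a')=b(\alpha a,a')+\varepsilon(a,a')+\varepsilon^*(a,a')$. On $U$ we have
\[
\res\gamma\,(a,a')=\langle\alpha a,a'\rangle+\langle\bar\alpha a,a'\rangle=0,\qquad \gamma(a,a)=b(\alpha a,a)+\rho(a,a)=\theta(a).\qedhere
\]
\end{proof}

We can now construct the finite invariant. With $N$ as in Lemma~\ref{lem:N}, put
\[
W=N^\sharp/N,\qquad V=Q/N .
\]
The form $\langle\,,\rangle$ is nondegenerate on $W$, and $V$ is Lagrangian. Choose $n$ so divisible that $N$ is a split $S_n$-lattice, that $\Lambda_n$ acts trivially on $W$, and that the image of $S_n$ in $\End(W)$ no longer shrinks. This image equals its own $p$th power, so it is a product of finite fields. Hence $W=\bigoplus_\fb W_\fb$, where $W_\fb$ is a vector space over $S_n/\fb$ and is dual to $W_{\bar\fb}$. The summands $W_\fb+W_{\bar\fb}$ are the \emph{parties}.

For $p=2$ the form $q$ descends to $W$. Let $W_0$ be the sum of the $W_\fb$ with $\fb$ unramified; note that $\alpha$ acts on it. Given $v\in V\cap W_0$, choose a lift $a\in Q\cap\fr^mN^\sharp$ with $m$ large, and put $s(v)=s(a)$. Two lifts differ by an element of $\fr^{m-1}N$, so this is well defined by Lemma~\ref{lem:split}.

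The function $s$ depends only on the action of $\alpha$ on $W_0$, and not otherwise on $\alpha$ or on the level. Indeed, two choices of $\alpha$ differ by an element $\delta=\bar\delta$, and $b(\delta a,a)=\langle\alpha\delta a,a\rangle$. If $\delta$ kills $W_0$, then $\alpha\delta a\in N$ for a suitable lift $a$, and this value is zero.

\begin{defi}\label{def:state}
The \emph{state} of a code is $(W,\langle\,,\rangle,V)$, together with $q$ and $s$ if $p=2$. An \emph{isomorphism} of states is an eventually $S_n$-linear isomorphism preserving these data, where $s$ is computed with the same $\alpha$ on both sides.

If $f=1$, we choose $\theta$ in its class so that $N$ is the largest subgroup of $Q$ which is eventually a lattice, and we omit $s$.
\end{defi}

The choice required for $f=1$ is possible. If $N_1$ is that largest lattice, then $s$ is linear on $\fr^mN_1$ and vanishes on $\fr^mN$. Extend it to a functional on the finite module $Q/\fr^mN$, add this periodic functional to $\theta$, and apply Lemma~\ref{lem:split}. By further adding a functional on $V$, we can change $s$ on $V\cap W_0$ by any linear function. So for $f=1$ any isomorphism of states can be made to preserve $s$.

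By an \emph{abstract state} we mean a finite module $W$ with data having the properties above. In particular $q$ vanishes on $V$, we have $q(v)=\langle\alpha v,v\rangle$ on $W_0$, and $s$ has polarization $\langle\bar\alpha v,v'\rangle$. It is \emph{reduced} if $V$ contains no nonzero $S_n$-submodule $V'$ with $s|_{V'\cap W_0}=0$; when there is no $s$, this last condition is dropped. It is \emph{hyperbolic} if $W$ is the direct sum of two $S_n$-submodules on which $\langle\,,\rangle$ and $q$ vanish.

\begin{prop}\label{prop:realize}
The state of a code is reduced. Every reduced hyperbolic abstract state is the state of a code.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:split}, the preimage in $Q$ of a submodule $V'\subseteq V$ is eventually split if and only if $s$ vanishes on $V'\cap W_0$. So reducedness is equivalent to the maximality of $N$.

Given a hyperbolic decomposition $W=W'\oplus W''$, choose a surjection $F\to W'$ from a free $S_n$-module, with kernel $F'$. The lattice $N=F'\oplus F^\vee\subseteq\Hyp(F)$ has $N^\sharp=F\oplus F'^\vee$, so $N^\sharp/N\cong W$. Let $Q\subseteq N^\sharp$ be the preimage of $V$. It is an $R_n$-module with $Q^\sharp=Q$. For odd $p$ put $\theta(a)=b(a,a)/2$.

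For $p=2$ the form $\langle\bar\alpha a,a'\rangle$ is alternating on $Q$. Extend the given $s$ to a quadratic form on $Q/(N\cap\fr^mN^\sharp)$ with this polarization, and put $\theta(a)=b(\alpha a,a)+s(a)$. This is eventually a charge form, and it is eventually split on $N$ by Lemma~\ref{lem:split}. Now apply Proposition~\ref{prop:theta} and Lemma~\ref{lem:stable}.
\end{proof}

\section{The classification}

Let $Q$ and $Q'$ be charge forms, and let $\varphi\colon W\to W'$ be an isomorphism of their states, preserving $s$ if $p=2$. Consider the lattice
\[
U=\{(a,a')\in N^\sharp\oplus N'^\sharp \mid \varphi[a]=[a']\}
\]
with the form $b\oplus(-b')$. The graph of $\varphi$ is Lagrangian, so $U=U^\sharp$. A \emph{gluing along $\varphi$} is a smooth charge form on $U$, with this polarization, which agrees with $\theta\oplus(-\theta')$ on $U_0=U\cap(Q\oplus Q')$.

\begin{lemma}\label{lem:glue}
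Gluings exist, and for each of them $Q'\perp U\cong Q\perp\Hyp(N')$ eventually.
\end{lemma}

\begin{proof}
Existence is clear for odd $p$. Let $p=2$. Since $\varphi$ preserves $q$, the form $\langle\bar\alpha\,\cdot\,,\cdot\rangle$ is alternating on $U$. It factors through $U/\fr^mU$ for large $m$. Since $\varphi$ preserves $s$, the function $s\oplus s'$ vanishes on $U_0\cap\fr^mU$. It therefore extends to a quadratic form on $U/\fr^mU$ with the above polarization. By Lemma~\ref{lem:split} this defines a gluing.

In $Q'\perp U$ consider the lattice $M=\{(a';0,a')\mid a'\in N'\}$, on which the quadratic form vanishes. The map $U\to M^\vee\cong N'^\sharp$ is the second projection, up to sign, so it is surjective. Moreover
\[
M^\perp=\{(a';a,a')\mid(a,a')\in U_0\},
\]
and the quadratic form takes the value $\theta'(a')+\theta(a)-\theta'(a')=\theta(a)$ on such an element. Hence $M^\perp/M\cong Q$, and Lemma~\ref{lem:hyp} applies.
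\end{proof}

\begin{thm}\label{thm:smooth}
For codes $\sC$ and $\sC'$ supported on $Z$, the following are equivalent.
\begin{itemize}
\item[(i)] There are smooth codes $\sB,\sB'$ supported on $Z$ with $\sC\perp\sB\sim\sC'\perp\sB'$.
\item[(ii)] The codes have the same $t$ and $f$, and isomorphic states.
\end{itemize}
\end{thm}

\begin{proof}
If $U$ is smooth, the lattice attached to $Q\perp U$ by Lemma~\ref{lem:N} contains $U$, and so it equals $N\perp U$. Thus adding a smooth code does not change the state, and (i) implies (ii) by Propositions~\ref{prop:mobile} and~\ref{prop:theta}. The converse follows from Lemma~\ref{lem:glue}, since every smooth charge form belongs to a code.
\end{proof}

To pass from this theorem to actual phases we have to cancel smooth summands. On a factor of $K_n$ which is stable under the involution, $b$ corresponds to a hermitian form with values in a line. The fixed field is a function field in one variable over a finite field, so quadratic forms in five or more variables over it are isotropic \cite{Lang}. Therefore hermitian forms of rank at least three are isotropic. It follows in the usual way that hermitian forms are classified by rank and determinant.

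\begin{prop}\label{prop:cancel}
Let $U$ be smooth. If $Q\perp U$ and $Q'\perp U$ are eventually isometric, then so are $Q$ and $Q'$.
\end{prop}

\begin{proof}
Fix a level at which the isometry exists and $N$ and $U$ are split lattices. The modules $Q$ and $Q'$ have the same ranks. The part of $U$ supported on the curves where these ranks vanish is preserved by the isometry, so we may discard it together with those curves. From now on we only coarse-grain by powers of $p$. Each factor $p$ multiplies all ranks by $p$.

We claim that $Q$ eventually has an orthogonal summand $\Hyp(S^6)$. Once all ranks are at least three, $E$ has a totally isotropic $K_n$-submodule $E_0$ which is nonzero on every curve. This follows from the preceding remarks for stable curves, and it is clear for pairs of curves exchanged by the involution. Put $M^+=E_0\cap N^\sharp$. By Lemma~\ref{lem:split}, $\theta$ vanishes on a lattice $M^-\subseteq E_0\cap N$ of finite index in $M^+$. Under further coarse-graining the ranks of $M^+$ grow while this index stays fixed. By the elementary divisor theorem, $M^-$ then contains a direct summand $M\cong S^6$ of $M^+$. It is also a direct summand of $N^\sharp$, so $N\to M^\vee$ is surjective. Lemma~\ref{lem:hyp} proves the claim.

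Adding $-U$ and a hyperbolic form, we may assume that $U$ is a sum of copies of $\Hyp(S)$. By induction it suffices to treat one copy. So suppose that
\[
X=Q\perp H_1=Q'\perp H_2,\qquad H_1\cong H_2\cong\Hyp(S),\qquad M\oplus M^\vee\subseteq Q .
\]
Put $M'=M\cap Q'$ and $M''=M^\vee\cap Q'$. These are the kernels of the projections to $H_2$, so they are direct summands of corank at most two. The map $M'\to(M'')^\vee$ therefore has rank at least $6-4=2$ modulo every maximal ideal. By the elementary divisor theorem, its image contains a free direct summand of rank one. Let $a\in M'$ map to a generator. Then $M''\to(Sa)^\vee$ is surjective, and a section gives a plane $H_3\cong\Hyp(S)$ inside $Q\cap Q'$.

Write $Q=H_3\perp Q_3$ and $Q'=H_3\perp Q_3'$. Then
\[
Q\cong H_1\perp Q_3=H_3^\perp=H_2\perp Q_3'\cong Q'.\qedhere
\]
\end{proof}

Let $\mathcal G$ be the Grothendieck group of smooth charge forms up to eventual isometry. On a lattice in $E$, the form $b$ corresponds to a hermitian form with values in the invertible module $\omega=S_n^\vee$. Its \emph{determinant} is the top exterior power on each curve, with the induced hermitian form. We call a curve of $Z_n$ a \emph{line} if it is a one-dimensional subtorus.

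\begin{lemma}\label{lem:G}
Let $U$ and $U'$ be split $S_n$-lattices of the same ranks which are charge forms, both supported on one orbit of curves under the involution. Then $[U]=[U']$ in $\mathcal G$ in each of the following cases.
\begin{itemize}
\item[(i)] The orbit consists of two curves, and the determinants are isomorphic as modules.
\item[(ii)] The orbit is a line.
\item[(iii)] The orbit is a single curve, $p$ is odd, and the determinants are isometric.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i), $U$ is hyperbolic on its restriction to one of the two curves. That restriction is determined by its rank and determinant, by Steinitz's theorem. In case (ii), $U$ is a nonsingular quadratic form over a Laurent ring $k[w^{\pm1}]$, and we apply (W) with $d=1$.

In case (iii), we first check that $\omega$ has an invariant generator after completion at each prime of the fixed ring. At unramified primes this is Galois descent. At a ramified prime the completion is $\kappa[[\pi]]$ with $\bar\pi=-\pi$. The element $\varpi=z^n-z^{-n}$ is anti-invariant, so it has odd valuation $e$. Use the basis $1,\pi,\dots,\pi^{e-1}$ over $\kappa[[\varpi]]$. The trace of the coefficient of $\pi^{e-1}$ is then an invariant generator of $\omega$.

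The completions of $U$ and $U'$ are thus ordinary unimodular hermitian modules with $2$ invertible. They are diagonalizable and are classified by rank and determinant. Every unit of norm one is the determinant of an automorphism. The same statements hold over the function field.

Fix an isometry $\delta$ of the determinants. We obtain an isometry $g\colon E\to E'$ of the generic fibres and isometries $g_v\colon U_v\to U'_v$ of all completions, each of determinant $\delta$. In rank one we are done. In higher rank we use strong approximation \cite{Prasad}: the rational points of a simply connected almost simple group over a global function field are dense in its adelic points away from a finite set of places, provided the group is noncompact at one of those places. The places over $z=0$ and $z=\infty$ are exchanged by the involution, so $SU(E)$ is a special linear group there. Hence there is an $h\in SU(E)$ with $hU_v=g^{-1}g_vU_v$ for all $v$. Then $gh$ is an isometry $U\to U'$.
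\end{proof}

\begin{thm}\label{thm:main}
Let $\sC$ and $\sC'$ be codes supported on $Z$.
\begin{itemize}
\item[(a)] We have $\sC\sim\sC'$ if and only if they have the same $t$ and $f$ and there is a gluing $U$, along an isomorphism of their states, with $[U]=[\Hyp(N')]$ in $\mathcal G$. For $f=1$ any representatives $\theta,\theta'$ as in Definition~\ref{def:state} may be used for the gluing.
\item[(b)] Suppose that $p$ is odd, or that eventually every curve of $Z_n$ stable under the involution is a line. Then $\sC\sim\sC'$ if and only if they have the same $t$ and $f$, their states are isomorphic, and $N$ and $N'$ eventually have equal ranks and isometric determinants.
\end{itemize}
\end{thm}

\begin{proof}
(a) If such a gluing exists, Lemma~\ref{lem:glue} and Proposition~\ref{prop:cancel} show that $Q$ and $Q'$ are eventually isometric. Conversely, suppose $Q=Q'$. The formula
\[
\theta_U(a,a')=\theta(a-a')+b(a-a',a')
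\]
defines a gluing along the identity. It vanishes on the diagonal, so $U\cong\Hyp(N^\sharp)\cong\Hyp(N)$ by Lemma~\ref{lem:hyp}.

(b) The conditions are clearly necessary. Assume they hold, and let $U$ be any gluing. The isometry of Lemma~\ref{lem:glue} restricts to an isometry $N'\perp U\cong N\perp\Hyp(N')$. So $U$ and $\Hyp(N')$ eventually have equal ranks and isometric determinants. By Lemma~\ref{lem:G} they have the same class in $\mathcal G$, and (a) applies.
\end{proof}

\begin{remark}
The state stabilizes at a finite level, after which the search for an isomorphism is a finite problem. Proposition~\ref{prop:realize} does not say which non-hyperbolic states occur. For foliated phases there are none, as we show next.
\end{remark}

\section{An application to foliated fracton phases}

Suppose now that $Z$ is a union of $m$ lines. Each has a coordinate ring $k[\Lambda/\Lambda^{(i)}]=k[w_i^{\pm1}]$, where $\Lambda^{(i)}$ is a direct summand of rank two. The code $\sC(k[w_i^{\pm1}])$ is a stack of two-dimensional toric codes parallel to the plane $\Lambda^{(i)}$. Two codes supported on $Z$ are in the same \emph{foliated phase} if they are in the same phase after adding such stacks, of any periods; compare \cite{SSWC} and \cite[\S7]{CSS}. By (W), every smooth code becomes a sum of stacks after adding stacks to it. So this relation is the one in Theorem~\ref{thm:smooth}(i).

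Since $\Lambda_n$ acts trivially on $W$, there is one party $W_i$ for each line, with residue field $k$. All parties are ramified, so the invariant $s$ is absent. The lattice $N$ is the sum of the groups of planons in the $m$ directions. Thus $V=Q/N$ is the group of quotient superselection sectors of \cite{SSC} for the summand $X_Q$.

\begin{cor}\label{cor:foliated}
The foliated phases supported on $Z$ correspond bijectively to the choices of $t$ and $f$ as in Proposition~\ref{prop:mobile}, together with an isomorphism class of tuples $(W_1,\dots,W_m;V)$ such that:
\begin{itemize}
\item[(i)] each $W_i$ is a finite symplectic space over $k$ if $p$ is odd, and a finite hyperbolic quadratic space if $p=2$;
\item[(ii)] $V\subseteq W_1\oplus\dots\oplus W_m$ is Lagrangian, and totally singular if $p=2$;
\item[(iii)] $V\cap W_i=0$ for all $i$.
\end{itemize}
Two codes in the same foliated phase are in the same phase if and only if, at a common level, their modules $Q$ have the same rank on each line.
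\end{cor}

\begin{proof}
Condition (iii) says that the state is reduced. By Theorem~\ref{thm:smooth} and Proposition~\ref{prop:realize}, the bijection follows once we know that $W_i$ is always hyperbolic. This is automatic for odd $p$.

For $p=2$, choose a level at which the component $N_i$ of $N$ has even rank over its Laurent ring $k[w^{\pm1}]$. The determinant of its hermitian form is invariant under the involution, and is a unit times $(w-1)^{\dim W_i}$. So it is a power of $(w-1)(\bar w-1)$, which is a norm. The generic form is therefore hyperbolic; let $E_0$ be a Lagrangian for it. The image of $E_0\cap N_i^\sharp$ in $W_i$ is its own annihilator, and $q$ vanishes on it. Hence $W_i$ is hyperbolic.

The last statement follows from Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:G}(ii).
\end{proof}

For odd $p$, a Lagrangian $V$ is the stabilizer group of a pure state shared among $m$ parties, up to Pauli operators, and isomorphisms are local Clifford operations. For $p=2$, the form $q$ distinguishes the real Pauli operators from the imaginary ones. We then obtain real stabilizer states, up to real local Clifford operations. This is the bijection of the introduction.

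For a set $J$ of at least two of the lines, let $M_J\subseteq\prod_{i\in J}k[w_i^{\pm1}]$ consist of the tuples whose entries all have the same value at $1$. The state of $\sC(M_J)$ has a hyperbolic plane at each $i\in J$, and $V$ is the sum of the diagonal in $k^J$ and its annihilator. This is the GHZ state on $J$. For the three coordinate axes, $\sC(M_J)$ is the X-cube model. For two of them it is the anisotropic model of \cite{SSC}. We use the same names for arbitrary directions.

\begin{cor}
Let $p$ be odd and $m\le3$. Every code supported on $Z$ is in the same foliated phase as a unique sum of three-dimensional toric codes, anisotropic models and X-cube models.
\end{cor}

\begin{proof}
Every tripartite stabilizer state on qudits of prime dimension is locally Clifford equivalent to a product of GHZ states, Bell pairs and unentangled qudits \cite{BFG,LG}. The number of GHZ states is the codimension in $V$ of the sum of the subspaces $V\cap(W_i\oplus W_j)$. The numbers of Bell pairs are then determined by the dimensions of the $W_i$.
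\end{proof}

\begin{example}[A second qubit X-cube phase]
Let $p=2$ and $m=3$. Let each $W_i$ be the plane of Pauli operators $X,Y,Z$ on one qubit, with $q(X)=q(Z)=0$ and $q(Y)=1$. The subspace spanned by $YYI$, $IYY$ and $XXX$ satisfies the conditions of Corollary~\ref{cor:foliated}. As a symplectic datum it is isomorphic to the GHZ state. However, the nonzero element of $V\cap(W_1\oplus W_2)$ has nonsingular components, whereas for the GHZ state they are singular. We obtain a foliated phase which has the same $V$ and the same symplectic parties as the X-cube model, but is not Clifford equivalent to it.
\end{example}

\begin{example}[The cubic code]
We finish with a code which is not foliated. Let $p=2$, let $x_1,x_2,x_3$ be a basis of $\Lambda$, and let
\[
M=R_1/(1+x_1+x_2+x_3,\ 1+x_1x_2+x_2x_3+x_3x_1).
\]
Then $\sC(M)$ is the cubic code. Put $x_i=1+\zeta^{i-1}u$, where $\zeta\in\F_4\smallsetminus\F_2$. This identifies the normalization of $M$ with a localization of $\F_4[u]$, and $M$ with the functions whose value at $u=0$ lies in $\F_2$.

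At the four punctures, the valuations of $(x_1,x_2,x_3)$ are the three basis vectors and $(-1,-1,-1)$. These directions are not stable under negation, so no image of the curve is stable under the involution. A translation between geometric components has to match the punctures, and only the identity does. Hence coarse-graining by an odd factor is birational on the curve, and its normalization has trivial Picard group at every level.

The state of the cubic code therefore has the single party $\F_4\oplus\F_4^{*}$, where the star denotes the dual space, with $V=\F_2\oplus\F_2^\perp$ and $s=0$. By Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:G}(i), every code supported on this curve and its inverse is determined, up to phase, by $t$, $f$, its rank and its state.
\end{example}

\end{document}
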